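# On Endoscopic Transfer over Chiral Hyperbolic Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Leslie's conjecture on the existence of endoscopic smooth transfer for the unitary symmetric spaces $U(2n)/U(n)\times U(n)$ and for their tangent spaces, in every rank and over every $p$-adic field. We also prove its counterpart over the real numbers, where one sums over signatures. In analogy with work of Fyodorov, we combine a chiral Hubbard–Stratonovich identity with a volume element taken without absolute value.

## 1 Introduction

The stabilization of the Arthur–Selberg trace formula rests on two local statements, the fundamental lemma and the existence of smooth transfer. Both compare signed sums of orbital integrals on a group with unsigned sums on smaller, "endoscopic" groups [1], and both are now theorems [2, 3, 4]. Relative trace formulae, which detect periods of automorphic forms, may need a similar stabilization. Leslie developed such a theory for the unitary Friedberg–Jacquet periods, that is, for the symmetric spaces $U(2n)/U(n)\times U(n)$. He formulated relative versions of both statements [5, 7] and proved the fundamental lemma [6, 7]. The existence of smooth transfer was left as a conjecture.

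To state it, let $E/F$ be a quadratic extension of local fields of characteristic zero, with quadratic character $\eta$. Fix a character $\omega$ of $E^\times$ such that
$$\omega(t)=\eta(t)|t|,\qquad t\in F^\times . \tag{1}$$
For $\mathbb C/\mathbb R$ we take $\omega(z)=z$. The symbol $\mathcal S$ denotes Schwartz functions, so that $\mathcal S=C_c^\infty$ for $p$-adic $F$.

For a Hermitian space $V$ of dimension $n$, let $\mathfrak h(V)$ be the space of self-adjoint operators, and put
$$M(V)=\bigsqcup_W \operatorname{Hom}_E(W,V).$$
Here $W$ runs over the finitely many classes of $n$-dimensional Hermitian spaces. The "chiral" matrices $\begin{pmatrix}0&X\\-X^*&0\end{pmatrix}$ form the tangent space of $U(V\oplus W)/U(V)\times U(W)$. The invariant of $X$ under $U(V)\times U(W)$ is the characteristic polynomial of $XX^*$. (Leslie uses $-XX^*$, which amounts to changing the sign of the form on $W$.)

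Fix $n=a+b$ with $a,b\ge0$, and Hermitian spaces $V_a,V_b$ of these dimensions and of maximal Witt index. For monic polynomials $P,Q$ over $F$ of degrees $a,b$, with roots $p_i,q_j$, put $\operatorname{Res}(P,Q)=\prod(p_i-q_j)$. If $x\in\mathfrak h(V)$ has separable characteristic polynomial $\chi_x=PQ$, let $\epsilon(x,Q)$ be the value of $\eta$ on the Gram determinant of $\ker Q(x)$. A function $f^e$ on $M(V_a)\times M(V_b)$ is a *transfer* of a function $f$ on $M(V)$ if
$$\sum_{(X_a,X_b)}O(X_a,X_b;f^e)=\omega(\operatorname{Res}(P,Q))\sum_X\epsilon(XX^*,Q)\,O(X;f) \tag{2}$$
whenever $PQ$ is separable and does not vanish at $0$. The sums run over the orbits with invariants $(P,Q)$ and $PQ$ respectively, and an empty sum is zero. The orbital integrals $O$ are taken with compatible measures on the stabilizers, which are isomorphic tori. Up to a constant, $\omega(\operatorname{Res})\,\epsilon$ is the Langlands–Shelstad factor used in [5].

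For $p$-adic $F$ the values $P(0),Q(0)$ determine the component of $M(V_a)\times M(V_b)$ that contributes. Thus (2) says that each component of $f^e$ is a transfer in Leslie's sense. Over $\mathbb R$ several signatures can contribute at once, and we keep their sum.

For the symmetric space itself one replaces $M(V)$ by
$$Y(V)=\bigsqcup_{W,W'}\{(X,X')\in \operatorname{Hom}(W,V)\times\operatorname{Hom}(W',V):\ XX^*+X'X'^*=1\}, \tag{3}$$
with the action of $U(V)\times U(W)\times U(W')$. Transfer is again defined by (2), now with $PQ$ nonzero at both $0$ and $1$. The dictionary with [7] is given in Section 2.3.

If $f$ is supported on invertible $X$, integration along the fibres of $X\mapsto XX^*$ gives a smooth function on $\mathfrak h(V)$, and ordinary endoscopy supplies $f^e$. This is Leslie's partial result [5]. The difficulty lies at $\det X=0$. The fibres are in general non-compact, and their integrals become unbounded there. As far as we know, apart from the unramified functions covered by the fundamental lemma, transfer has been available only under support conditions of this kind. For the global applications see Leslie, Xiao and Zhang [8].

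Our approach has parallels in Fyodorov's paper [9] on Hubbard–Stratonovich (HS) transformations. He found that Gaussian identities survive on non-compact "hyperbolic" domains, including chiral ones, provided the factors of the volume element are taken *without absolute value* (see also [10]). In the same paper, following [11], he eliminated integration variables by Fourier transforming the distribution of their Gram matrix, which gives an Ingham–Siegel integral. Both ideas have counterparts here. Over $\mathbb R$ the factor $\omega(\operatorname{Res})$ is a ratio of Vandermonde determinants without absolute value. After the Ingham–Siegel transformation, the chiral HS identity becomes the inversion $y\mapsto-y^{-1}$, and the signed factor has exactly the covariance that this inversion requires.

The main goal of this paper is to prove the following two statements.

**Theorem 1.** *Every $f\in\mathcal S(M(V))$ has a transfer $f^e\in\mathcal S(M(V_a)\times M(V_b))$. If $f$ has compact support, $f^e$ can be chosen with compact support.*

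**Theorem 2.** *Every $f\in C_c^\infty(Y(V))$ has a transfer $f^e\in C_c^\infty(Y(V_a)\times Y(V_b))$.*

The use of the Fourier transform to enlarge a class of transferable functions goes back to Waldspurger [3], Jacquet and W. Zhang [12]. The compactification of $\mathfrak h(V)$ used below is that of the doubling method [13]. The new ingredients are the covariance just described and the decomposition (14), which shows that the singular matrix pencils in this compactification contribute nothing. The results we quote are labelled (K1)–(K4). Technical details are given in Appendices A, B and C.

## 2 Transfer identities over chiral domains

### 2.1 Tangent space case

We start by rewriting (2) in terms of a signed volume element. Call $h(P,Q)$ a *test function* if it is bounded, Borel, and compactly supported in the set where $PQ$ is separable and nonzero at $0$. We regard $h$ as an invariant function on $\mathfrak h^e=\mathfrak h(V_a)\times\mathfrak h(V_b)$, and we lift it to the bounded invariant function
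$$h^\kappa(x)=\sum_{PQ=\chi_x}\frac{\epsilon(x,Q)}{\omega(\operatorname{Res}(P,Q))}\,h(P,Q) \tag{4}$$
on $\mathfrak h(V)$. Write $u\leftrightarrow u^e$ if
$$\int_{\mathfrak h(V)}u\,h^\kappa=\int_{\mathfrak h^e}u^e\,h\qquad\text{for all test functions }h. \tag{5}$$
For integrable $u,u^e$, dominated convergence shows that it makes no difference whether the supports of the $h$ avoid $PQ(0)=0$, or any other given hypersurface.

For $f\in\mathcal S(M(V))$, let $u_f\in L^1(\mathfrak h(V))$ be the density of the image of $f\,dX$ under $X\mapsto x=XX^*$. On invertible $X$ this map is a principal $U(W)$-bundle over an open set. We have $dX=dx\,dg$ for a suitable Haar measure $dg$, because both sides scale by $|\det k|_E^n$ under the transitive action $X\mapsto kX$ of $GL(V)$. Hence $f$ and $u_f$ have the same orbital integrals.

By Weyl's integration formula, $dx$ is $|\operatorname{Disc}\chi|^{1/2}d\chi$ times the orbital measures. Moreover, for $\chi=PQ$,
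$$d\chi=|\operatorname{Res}|\,dP\,dQ,\qquad |\operatorname{Disc}\chi|=|\operatorname{Disc}P\,\operatorname{Disc}Q|\,|\operatorname{Res}|^2 .$$
Regular orbital integrals are continuous, so (2) is equivalent to $u_f\leftrightarrow u_{f^e}$. Constants arising from the normalization of measures are absorbed in $f^e$.

In the same way, for Schwartz functions (5) is ordinary endoscopic matching on unitary Lie algebras. Fix a nontrivial additive character $\psi$ of $F$, and write $\check\phi$ for the inverse of the Fourier transform with kernel $\psi(\operatorname{Tr}xy)$.

**(K1)** *Every $\phi\in\mathcal S(\mathfrak h(V))$ admits $\phi^e\in\mathcal S(\mathfrak h^e)$ with $\phi\leftrightarrow\phi^e$. There is a constant $c\neq0$ such that, for Schwartz functions, $\phi\leftrightarrow\phi^e$ implies $\check\phi\leftrightarrow c\,\check\phi^e$.*

For $p$-adic $F$ this is Waldspurger's theorem [3] combined with [4]; Xiao [14] gave a direct proof for unitary groups. For $F=\mathbb R$ see [2] and Chen–Luo [15].

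We cannot apply (K1) to the singular function $u_f$. Instead we pass to its Fourier transform, the Ingham–Siegel type integral
$$\Phi_f(y)=\int_{M(V)}f(X)\,\psi(\operatorname{Tr}yXX^*)\,dX,\qquad \check\Phi_f=u_f . \tag{6}$$
Its behaviour at infinity is governed by the chiral HS identity
$$\int_{\operatorname{Hom}(W,V)}\psi\big(\operatorname{Tr}(yXX^*+XZ^*+ZX^*)\big)\,dX=\gamma_W\,\omega(\det y)^{-n}\,\psi(-\operatorname{Tr}y^{-1}ZZ^*). \tag{7}$$
This holds for invertible $y$, in the sense of tempered distributions in $Z$, with $\gamma_W\ne0$ independent of $y$. To obtain it, complete the square and diagonalize the Hermitian form $\operatorname{Tr}X^*yX$, whose discriminant is a constant times $(\det y)^n$. Then use Weil's formula $\int_E\psi(tz\bar z)\,dz\propto\omega(t)^{-1}$ [16].

Let $\mathcal F$ be the Fourier transform on $M(V)$ with kernel $\gamma_W^{-1}\psi(\operatorname{Tr}(XZ^*+ZX^*))$. Then (7) reads
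$$\Phi_{\mathcal Ff}=J\Phi_f,\qquad (J\Phi)(y)=\omega(\det y)^{-n}\,\Phi(-y^{-1}). \tag{8}$$

The range of (6) is known exactly. Call a pair $(A,B)$ of operators on $V$ a *frame* if $A^*B=B^*A$ and $\ker A\cap\ker B=0$. Let $I(V)$ be the space of smooth functions on frames such that
$$\Phi(Ag,Bg)=\omega(\det g)^{-n}\,\Phi(A,B),\qquad g\in GL(V). \tag{9}$$
Such a function is determined by $\Phi(y):=\Phi(1,y)$, $y\in\mathfrak h(V)$. Extension by zero gives $\mathcal S(\mathfrak h(V))\subset I(V)$. The space $I(V)$ is the degenerate principal series of $U(n,n)$ at $s=0$, induced from a unitary character that restricts to $\eta^n$ on $F^\times$.

**(K2)** *The map $f\mapsto\Phi_f$ sends $\mathcal S(M(V))$ onto $I(V)$.*

This is due to Kudla and Sweet [17] for $p$-adic $F$, and to Lee and Zhu [18] for $F=\mathbb R$. In the real case one passes from $K$-finite to smooth vectors by the Casselman–Wallach theorem [19]. Completed projective tensor products preserve surjections of Fréchet spaces, so $\mathcal S(M(V_a)\times M(V_b))$ likewise maps onto $I(V_a)\hat\otimes I(V_b)$. For $p$-adic $F$ all tensor products are algebraic.

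The group $U(V)$ acts on $I(V)$ by conjugating frames. The group $SL_2(F)$ acts by $(A,B)\mapsto(\alpha A+\beta B,\gamma A+\delta B)$, that is,
$$(\sigma\Phi)(y)=\omega(\det(\alpha+\beta y))^{-n}\,\Phi\big((\gamma+\delta y)(\alpha+\beta y)^{-1}\big). \tag{10}$$
The two actions commute, and $J$ is one of the operators $\sigma$. On $\mathfrak h^e$ we let $\sigma$ act on both factors, with the exponents $a$ and $b$ in place of $n$.

We now come to the point where the absence of the absolute value matters. Let $\tilde P,\tilde Q$ have the roots $-1/p_i$, $-1/q_j$, and put $d_P=\prod p_i$, $d_Q=\prod q_j$. Then
$$\operatorname{Res}(\tilde P,\tilde Q)=\operatorname{Res}(P,Q)\,d_P^{-b}\,d_Q^{-a},\qquad \epsilon(-y^{-1},\tilde Q)=\epsilon(y,Q). \tag{11}$$
Since $\omega(d_Pd_Q)^{-n}\,\omega(d_P)^b\,\omega(d_Q)^a=\omega(d_P)^{-a}\,\omega(d_Q)^{-b}$, substitution in (4) gives
$$J(h^\kappa)=(Jh)^\kappa . \tag{12}$$
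With $|\operatorname{Res}|$ in (4), the sign $\eta(d_P)^b\eta(d_Q)^a$ would have been left over.

The Jacobian of $y\mapsto-y^{-1}$ on $\mathfrak h(V)$ is $|\det y|^{-2n}$. Hence $J$ is unitary on $L^2$, and
$$\int (J\phi)\,h^\kappa=\eta(-1)^n\int\phi\,J(h^\kappa).$$
The same holds on $\mathfrak h^e$, with the same sign $\eta(-1)^{a+b}$. As $Jh$ is again a test function, (12) shows that $\phi\leftrightarrow\phi^e$ implies $J\phi\leftrightarrow J\phi^e$.

We claim that for all Schwartz functions $\phi,\phi^e$ and all $\sigma\in SL_2(F)$,
$$\phi\leftrightarrow\phi^e\quad\Longrightarrow\quad(\sigma\phi)^\vee\leftrightarrow c\,(\sigma\phi^e)^\vee . \tag{13}$$
Both functions on the right are integrable, by (K2).

Suppose first that $\beta=0$. Then $\sigma$ is composed of a translation $y\mapsto y+s\cdot 1$ and a dilation $y\mapsto t^2y$. The dilation carries the factor $\omega(t)^{n^2}$ on $\mathfrak h(V)$ and $\omega(t)^{a^2+b^2}$ on $\mathfrak h^e$. Both operations preserve Schwartz functions. They also preserve (5), because $\operatorname{Res}$ is translation invariant and homogeneous of degree $ab$. So (13) follows from (K1).

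By the Bruhat decomposition, any other $\sigma$ is an operator of this kind, followed by $J$, followed by a translation. The last translation multiplies $\check\Phi(x)$ by $\psi(s\operatorname{Tr}x)$, which can be absorbed in $h$. It therefore suffices to treat $\sigma=J$. We already know that $J\phi\leftrightarrow J\phi^e$, and Appendix A shows by truncation that the conclusion of (K1) holds for this pair. This proves (13).

It remains to see that the functions $\sigma\phi$ are sufficient. In Appendix B we prove that every $\Phi\in I(V)$ can be written as
$$\Phi=\Phi^0+\sum_{i=0}^n\sigma_i\phi_i,\qquad \sigma_i\in SL_2(F),\quad\phi_i\in\mathcal S(\mathfrak h(V)). \tag{14}$$
For $p$-adic $F$, the term $\Phi^0$ is a finite sum of expressions $g\Psi-\Psi$ with $g\in U(V)$ and $\Psi\in I(V)$. For $F=\mathbb R$ it is a finite sum of derivatives $\xi\Psi$ with $\xi\in\mathfrak u(V)$. By (K2) each $\Psi$ equals some $\Phi_{f'}$. Since $h^\kappa(XX^*)\,dX$ is $U(V)$-invariant, it follows that $\check\Phi^0\leftrightarrow0$.

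Now apply (14) to $\Phi_f$. Choose $\phi_i^e$ with $\phi_i\leftrightarrow\phi_i^e$ by (K1), and then a Schwartz function $f^e$ with
$$\Phi_{f^e}=c\sum_i\sigma_i\phi_i^e$$
by (K2). By (13) we have $u_f\leftrightarrow u_{f^e}$, so $f^e$ is a transfer of $f$. The assertion on supports is automatic for $p$-adic $F$, and it is proved for $F=\mathbb R$ in Appendix C. This proves Theorem 1.

Applying $J$ to (14) and using (8), we also see that $\mathcal Ff^e$ is a transfer of $\mathcal Ff$. We claim this only for the Schwartz function $f^e$ just constructed.

We shall need Theorem 1 for products $M(V_1)\times M(V_2)$, with the lift (4) taken in each factor. For $p$-adic $F$ this is immediate. For $F=\mathbb R$, the pairs $(f,f^e)$ with $u_f\leftrightarrow u_{f^e}$ form a closed subspace of a Fréchet space, and this subspace projects onto $\mathcal S(M(V))$. The completed tensor product of two such surjections is surjective. This gives (5) for products $h_1\otimes h_2$, and hence for all test functions. Appendix C covers products as well.

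### 2.2 Pseudounitary case: $a=b=1$

The simplest non-compact example shows the cancellation behind Theorem 1 explicitly. It is not needed for the proofs. Take $V=W=\mathbb C^2$ with the form $L=\operatorname{diag}(1,-1)$, and
$$f(X)=\exp\big(-\operatorname{Tr}(1+\tau L)XX^\dagger\big),\qquad \tau=\tanh v_0 ,$$
where $X^\dagger$ is the ordinary conjugate transpose. Over the eigenvalues $\lambda_1>\lambda_2>0$ there are two orbits, through $\operatorname{diag}(\sqrt{\lambda_1},\sqrt{\lambda_2})$ and $\operatorname{diag}(\sqrt{\lambda_2},\sqrt{\lambda_1})$. Denote their integrals by $O_+$ and $O_-$.

Write $X=g\,\operatorname{diag}(\cdot,\cdot)\,g'$ with $g,g'\in U(1,1)$. The matrices $g^\dagger g$ and $g'g'^\dagger$ range over the hyperboloid of matrices $\begin{pmatrix}r&z\\ \bar z&r\end{pmatrix}$ with $r=\sqrt{1+|z|^2}$. Integration over the second of them gives
$$O_\pm\propto\int_1^\infty\frac{e^{-N}}{N}\,dr,\qquad N^2=w^2+4\mu^2\lambda_1\lambda_2,$$
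where $w=(\lambda_1-\lambda_2)r\pm\tau(\lambda_1+\lambda_2)$ and $\mu=\sqrt{1-\tau^2}$. The substitution $w=\mu(\lambda_1e^v-\lambda_2e^{-v})$ yields
$$(\lambda_1-\lambda_2)\,O_\pm\propto\int_{\pm v_0}^\infty e^{-\mu(\lambda_1e^v+\lambda_2e^{-v})}\,dv .$$
These are incomplete Macdonald functions, and each diverges logarithmically at the origin. The combination prescribed by (2), however, is
$$(\lambda_1-\lambda_2)(O_--O_+)\propto\int_{-v_0}^{v_0}e^{-\mu(\lambda_1e^v+\lambda_2e^{-v})}\,dv .$$
By symmetry the same formula holds for $\lambda_1<\lambda_2$. Putting $\lambda_i=|z_i|^2$ gives a Schwartz function on $\mathbb C^2$, as Theorem 1 requires on this quadrant. The sign removes the logarithm here just as it removes the Neumann function in [9].

### 2.3 Symmetric space variant of the transfer

We first relate (3) to Leslie's formulation. For $W=V$, a point $(X,X')$ is the first block row of an element of $U(V\oplus W')$. The orbits on this component of $Y(V)$ are then the double cosets of $U(V)\times U(W')$. Integration along fibres is surjective, so test functions on this component, on the group and on the symmetric space give the same orbital integrals.

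The contraction map of [7] is $2XX^*-1$, and this affine change alters the factor in (2) only by a constant. For $p$-adic $F$, the values of $P$ and $Q$ at $0$ and $1$ determine the contributing component of $Y(V_a)\times Y(V_b)$. Hence Theorem 2 contains the conjecture of [7].

From $dX=dx\,dg$ and $dX'=dx'\,dg'$ we see that the invariant measure on $Y(V)$ is $dx\,dg\,dg'$. So (2) is again equivalent to (5) for the densities of $x=XX^*$. We shall repeatedly use the fact that a submersion maps smooth compactly supported densities onto the smooth compactly supported densities on its image.

Fix a monic polynomial of degree $n$ and write it as $\chi_1\chi_2$, with $\chi_1=t^k$ and $\chi_2(0)\neq0$. Choose neighbourhoods $\Omega_i$ of $\chi_i$ so small that:

- members of $\Omega_1$ are coprime to members of $\Omega_2$;
- members of $\Omega_1$ do not vanish at $1$, and members of $\Omega_2$ do not vanish at $0$;
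- multiplication maps $\Omega_1\times\Omega_2$ isomorphically onto an open set $\Omega$.

By a partition of unity we may assume that $f$ is supported over such a set $\Omega$.

The operators $XX^*$, $X^*X$ and $1-X'^*X'$ have the same characteristic polynomial. Over $\Omega$, its factorization splits each of $V,W,W'$ into two orthogonal summands, and $X,X'$ are block diagonal for these splittings. The splittings depend smoothly and equivariantly on $(X,X')$. By Witt's theorem, the group $G=U(V)\times U(W)\times U(W')$ has finitely many orbits on the manifold of such splittings, and all of them are open. Therefore the maps
$$(g,y_1,y_2)\longmapsto g\,(y_1\oplus y_2),\qquad y_i\in Y(V_i)\text{ over }\Omega_i, \tag{15}$$
are submersions. As $V=V_1\oplus V_2$ runs through finitely many splittings, they cover the part of $Y(V)$ over $\Omega$.

Next, $X'$ is invertible over $\Omega_1$. There the map $Y(V_1)\to M(V_1)$, $(X,X')\mapsto X$, is a surjective submersion. Over $\Omega_2$ the same holds for $(X,X')\mapsto X'$. Consequently, in integrals of invariant functions of $x$, we may replace $f$ by a finite sum of smooth compactly supported densities on spaces $M(V_1)\times M(V_2)$. These lie over $\Omega_1\times\Omega_2$, and
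$$x=x_1\oplus x_2,\qquad x_1=X_1X_1^*,\qquad x_2=1-X_2X_2^* .$$
The substitution $x_2\mapsto1-x_2$ changes (4) only by a constant sign.

A factorization $\chi_x=PQ$ is the same as a pair of factorizations $\chi_{x_i}=P_iQ_i$, of degrees $(a_i,b_i)$ with $a_1+a_2=a$. We have $\epsilon(x,Q)=\epsilon(x_1,Q_1)\,\epsilon(x_2,Q_2)$ and
$$\operatorname{Res}(P,Q)=\operatorname{Res}(P_1,Q_1)\operatorname{Res}(P_2,Q_2)\,\rho,\qquad\rho=\operatorname{Res}(P_1,Q_2)\operatorname{Res}(P_2,Q_1).$$
The factor $\rho$ does not vanish over $\Omega_1\times\Omega_2$. Thus $h^\kappa(x_1\oplus x_2)$ is the sum, over the possible degrees, of the lifts in both factors of the function
$$\omega(\rho)^{-1}\,h(P_1P_2,\,Q_1Q_2).$$

Apply the product form of Theorem 1 to each term. We may choose the spaces of maximal Witt index so that $V_{a_1}\oplus V_{a_2}=V_a$ and $V_{b_1}\oplus V_{b_2}=V_b$. Multiply the resulting transfer by $\omega(\rho)^{-1}\vartheta(P_1Q_1,P_2Q_2)$, where $\vartheta\in C_c^\infty(\Omega_1\times\Omega_2)$ equals $1$ over the original support. This gives smooth compactly supported densities on the spaces
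$$M(V_{a_1})\times M(V_{a_2})\times M(V_{b_1})\times M(V_{b_2}).$$
The sum of their integrals against $h(P_1P_2,Q_1Q_2)$ equals $\int f\,h^\kappa$.

Finally we reverse the two reductions on the endoscopic side. On the supports we have $P_1Q_1(1)\neq0$ and $P_2Q_2(0)\ne0$, so the densities lift to the products of the corresponding spaces $Y$. Also $P_1$ is coprime to $P_2$ and $Q_1$ is coprime to $Q_2$, so the maps (15) for $V_a$ and $V_b$ are submersions there. Multiply by smooth compactly supported densities of mass one on the groups, push forward, and add. The result is a function $f^e\in C_c^\infty(Y(V_a)\times Y(V_b))$ with $\int f^eh=\int fh^\kappa$ for all test functions $h$. This proves Theorem 2.

## Appendix A: proof of the formula (13) for $\sigma=J$

Let $\theta\in C_c^\infty(F)$ equal $1$ near $0$. For $p$-adic $F$ take the indicator of the ring of integers. For $\varepsilon\in F^\times$ put
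$$\Psi_\varepsilon(y)=\theta(\varepsilon\det y)\,J\phi(y),\qquad \Psi^e_\varepsilon(y_a,y_b)=\theta(\varepsilon\det y_a\det y_b)\,J\phi^e(y_a,y_b).$$
The function $\Psi_\varepsilon$ is obtained by applying $J$ to a Schwartz function on whose support $|\det y|$ is bounded below. Inversion is an algebraic automorphism of the set $\det y\neq0$, so $\Psi_\varepsilon$ is a Schwartz function. The same holds for $\Psi_\varepsilon^e$.

The cut-off can be absorbed in $h$, so $\Psi_\varepsilon\leftrightarrow\Psi_\varepsilon^e$. By (K1), $\check\Psi_\varepsilon\leftrightarrow c\,\check\Psi^e_\varepsilon$. Since $h$ and $h^\kappa$ are bounded, it suffices to prove that $\check\Psi_\varepsilon\to(J\phi)^\vee$ in $L^1$ as $\varepsilon\to0$. The argument on $\mathfrak h^e$ is the same, with $y=y_a\oplus y_b$.

Let $F$ be $p$-adic. As $J\phi\in L^2$, we have $\Psi_\varepsilon\to J\phi$ in $L^2$. On the support of $J\phi$ the matrix $y^{-1}$ is bounded. For $z$ in a sufficiently small lattice $\Lambda$, the function $J\phi$ is therefore invariant under $y\mapsto y+z$, and on its support
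$$|\det(y+z)|=|\det y|\,|\det(1+y^{-1}z)|=|\det y| .$$
So all the $\Psi_\varepsilon$ are $\Lambda$-invariant, and all the $\check\Psi_\varepsilon$ are supported in the dual lattice. On this compact set, convergence in $L^2$ implies convergence in $L^1$.

Let $F=\mathbb R$. Derivatives of $y^{-1}$ and of $\log|\det y|$ are polynomials in $y^{-1}$. Hence any derivative of $\Psi_\varepsilon$ is a finite sum of terms
$$\theta_k(\varepsilon\det y)\,J\phi_k(y),\qquad\theta_k=(t\,d/dt)^k\theta,$$
with Schwartz functions $\phi_k$ independent of $\varepsilon$. The first factor is uniformly bounded. It tends pointwise to $1$ for $k=0$ and to $0$ for $k>0$. The second factor lies in $L^2$. By dominated convergence, $\Psi_\varepsilon\to J\phi$ in every Sobolev space $H^N$. For $2N>n^2$, the Cauchy–Schwarz inequality gives convergence of the inverse Fourier transforms in $L^1$.

## Appendix B: proof of the formula (14)

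A frame defines the subspace $L=\{(Av,Bv):v\in V\}$ of $V\oplus V$. It is Lagrangian for the form $(v,w')-(w,v')$ on pairs $(v,w)$, $(v',w')$. Let $\mathcal L$ be the compact variety of all Lagrangian subspaces. By (9), $I(V)$ is the space of smooth sections of a $U(V)$-equivariant line bundle $\mathcal E$ on $\mathcal L$. This bundle is algebraic when $F=\mathbb R$.

Let $Z\subset\mathcal L$ be the closed subvariety of *singular pencils*, on which $\det(\alpha A+\beta B)$ vanishes identically in $(\alpha,\beta)$. A nonzero binary form of degree $n$ has at most $n$ zeros. So $\mathcal L\setminus Z$ is covered by $n+1$ charts $\det(\alpha_iA+\beta_iB)\ne0$. The Schwartz sections on such a chart are exactly the functions $\sigma_i\phi$ with $\phi\in\mathcal S(\mathfrak h(V))$. By a partition of unity (see [21] for $F=\mathbb R$), every Schwartz section on $\mathcal L\setminus Z$ is a sum $\sum\sigma_i\phi_i$.

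To deal with $Z$ we use the localization principle. For $L\in Z$, let $D_L$ be the line of densities on the tangent space of the $U(V)$-orbit of $L$, and let $N_L^*$ be the conormal space of this orbit.

**(K3)** *For $p$-adic $F$, suppose that for every $L\in Z$ the stabilizer acts nontrivially on $\mathcal E_L\otimes D_L^{-1}$. For $F=\mathbb R$, suppose that its Lie algebra has no nonzero coinvariants on $\mathcal E_L\otimes D_L^{-1}\otimes\operatorname{Sym}^dN_L^*$, for any $d\geq0$. Then every section of $\mathcal E$ is the sum of a Schwartz section on $\mathcal L\setminus Z$ and finitely many terms $g\Psi-\Psi$, respectively $\xi\Psi$.*

The $p$-adic statement is due to Bernstein and Zelevinsky [20, §6]. The real one, in which no closure is taken, is the theorem on coinvariants in Schwartz functions of Aizenbud and Gourevitch [21]. (Our bundle reduces to their scalar formulation, with a unitary character, on the space of frames times $\mathbb C$. One adjoins to $U(V)$ the translations of $\mathbb C$ and the pairs $(g,w)$ with $g\in GL(V)$ and $\det g=w^2$. Such a pair acts on frames as in (9) and on $\mathbb C$ by $w^{-n}$.)

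To verify the hypothesis, regard the two projections $L\rightrightarrows V$ as a Kronecker module $K$ over $E$. Define the *defect* of such a module as $\dim L-\dim V$. We need Kronecker's classification of pencils in the following form [22].

**(K4)** *An indecomposable module has defect $1$, $0$ or $-1$. A square pencil is nonsingular exactly when all its indecomposable summands have defect $0$. If $K',K''$ are indecomposable and $K'$ has smaller defect than $K''$, then $\operatorname{Hom}(K'',K')=0$ and $\operatorname{Ext}^1(K',K'')=0$.*

**A one-parameter subgroup fixing $L$.** The algebra $\mathcal B=\operatorname{End}K$ consists of the operators on $V$ whose diagonal action preserves $L$. It is closed under adjoints, because $L=L^\perp$.

Let $e\in\mathcal B$ be an idempotent whose image has dimensions $(l,v)$. Then $(e^*V)^2$ is dual to $(eV)^2$, and $e^*L$ is the annihilator of $eL$ in it. So the image of $e^*$ has dimensions $(2v-l,v)$, and taking adjoints reverses the defect.

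Write $1=\sum e_s$ with primitive orthogonal idempotents, and put $H_0=\sum\operatorname{defect}(e_s)\,e_s$. By the Krull–Schmidt theorem, the class of $H_0$ modulo the radical of $\mathcal B$ is central and independent of the decomposition. Using the decomposition $1=\sum e_s^*$, we get $H_0^*\equiv-H_0$ modulo the radical.

Let $H$ be the semisimple part of $(H_0-H_0^*)/2$. It lies in $\mathcal B\cap\mathfrak u(V)$ and is congruent to $H_0$ modulo the radical. Its eigenvalues therefore belong to $\{1,0,-1\}$. Its $i$-eigenspace $K_i=(L_i\rightrightarrows V_i)$ is a sum of indecomposables of defect $i$. Since $H$ is skew, $V_1$ and $V_{-1}$ are dual. The dimensions $(\dim L_i,\dim V_i)$ are thus
$$K_1:(k+j,\,k),\qquad K_0:(m,\,m),\qquad K_{-1}:(k-j,\,k),\qquad n=m+2k .$$
Here $j\geq1$, because the pencil is singular. The subgroup $\lambda(t)=t^H$, $t\in F^\times$, lies in $U(V)$ and fixes $L$.

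**Its weights.** After extension of scalars to $E$, the infinitesimal action $\mathfrak u(V)\to T_L\mathcal L$ becomes the natural map $\operatorname{End}V\to\operatorname{Hom}(L,V^2/L)$. This is the direct sum of the blocks
$$\operatorname{Hom}(V_i,V_{i'})\longrightarrow\operatorname{Hom}(L_i,V_{i'}^2/L_{i'}).$$
Such a block has weight $i'-i$, kernel $\operatorname{Hom}(K_i,K_{i'})$ and cokernel $\operatorname{Ext}^1(K_i,K_{i'})$. By (K4), the blocks of negative weight are injective and the blocks of positive weight are surjective. In particular, all weights on $N_L^*$ are nonnegative.

Counting dimensions, the kernels for $(i,i')=(0,1),(-1,0),(-1,1)$ have dimensions $mj$, $mj$ and $2jk-j^2$. The weights on the Lie algebra of the stabilizer therefore add up to
$$2mj+2(2jk-j^2)=2jn-2j^2 .$$
The weights on $\mathfrak u(V)$ add up to zero. Hence $\lambda(t)$ acts on $D_L$ by $|t|^{2jn-2j^2}$.

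On the other hand, $\lambda(t)$ has determinant $1$ on $V$ and determinant $t^{2j}$ on $L$. For a frame $(A,B)$ of $L$, formula (9) gives
$$(\lambda(t)\Phi)(A,B)=\Phi(\lambda^{-1}A\lambda,\ \lambda^{-1}B\lambda)=|t|^{2jn}\,\Phi(A,B).$$
So $\lambda(t)$ acts on $\mathcal E_L\otimes D_L^{-1}$ by $|t|^{2j^2}$, which is nontrivial. For $F=\mathbb R$, all eigenvalues of $H$ on $\mathcal E_L\otimes D_L^{-1}\otimes\operatorname{Sym}^dN_L^*$ are at least $2j^2>0$, so there are no coinvariants. Thus (K3) applies, and (14) follows.

## Appendix C: compact supports over the real numbers

Let $f$ have compact support, and let $f^e$ be a Schwartz transfer. Multiply $f^e$ by a smooth compactly supported function of $PQ$ that equals $1$ over the support of $f$. This does not affect (5). We may therefore assume that $f^e$ is supported over a compact set $C$ of invariants.

We work on one component, a product of spaces $\operatorname{Hom}(W,V)$, with its group $G$ and any Euclidean norm. We shall construct a function in $C_c^\infty$ that has the same integrals as $f^e$ against all bounded $G$-invariant functions.

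If all invariants of a point $X$ vanish, its chiral matrices are nilpotent. By the graded Jacobson–Morozov theorem, $0$ then lies in the closure of $GX$. The invariants are homogeneous, so the directions of large points over $C$ approach this null cone. By compactness of the unit sphere there are $g_1,\dots,g_N\in G$, a number $R$, and smooth functions $\zeta_k$, bounded with all their derivatives, such that:

- $|X|\ge1$ and $|g_kX|\le|X|/2$ on the support of $\zeta_k$;
- $\sum_k\zeta_k=1$ at all points over $C$ with $|X|\geq R$.

Put $T\varphi=\sum_k(\zeta_k\varphi)\circ g_k^{-1}$. The operator $T$ preserves the property of being supported over $C$. The functions $\varphi$ and $(1-\sum\zeta_k)\varphi+T\varphi$ have the same invariant integrals.

By the chain rule, for $i\geq1$ the derivatives of order $d$ of $T^if^e$ at $X$ are bounded by
$$C_d^{\,i}\,\sup\big\{|\partial^\nu f^e(X')|:\ |\nu|\le d,\ |X'|\geq2^{i-1}\max(1,|X|)\big\}.$$
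Since $f^e$ is a Schwartz function, the series $\sum_iT^if^e$ converges in $\mathcal S$. The function
$$\Big(1-\sum_k\zeta_k\Big)\sum_{i\geq0}T^if^e$$
is smooth, is supported in $|X|\le R$, and has the same invariant integrals as $f^e$. It is the required compactly supported transfer.
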